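# The Banach–Mazur compactum is a Hilbert cube in every dimension n ≥ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Banach–Mazur compactum $BM(n)$ is homeomorphic to the Hilbert cube $Q$ for every $n\ge3$. It has been known since the 1990s that this fails for $n=2$. The result follows from an orbit-space version of Keller's theorem: if a compact Lie group $G$ acts affinely on a metrizable compact convex set $K$, and the normalizer of a maximal torus has an infinite-dimensional fixed set, then $K/G\cong Q$. The same method settles West's problem on hyperspaces of groups: for a compact connected Lie group $G$, the space $2^G/G$ is a Hilbert cube if and only if $G$ is non-abelian.

## 1. Introduction

Let $Q=[0,1]^{\mathbb N}$, and let $\cong$ denote homeomorphism.

Banakh and Hetman [BH] characterized approximatively polyhedral convex sets in order to recognize the topology of spaces of closed convex sets. The resulting classification [BHS] extends the theorem of Nadler, Quinn and Stavrakas [NQS] that the non-empty compact convex subsets of $\mathbb R^n$, $n\ge2$, form a copy of $Q\times[0,1)$.

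The recognition problem is much less well understood when equivalent convex sets are identified. The central example is the *Banach–Mazur compactum* $BM(n)$. This is the space of isometry classes of $n$-dimensional real normed spaces, or of linear equivalence classes of origin-symmetric convex bodies, with the metric
$$d(E,F)=\log\inf\{\|A\|\,\|A^{-1}\| : A:E\to F\text{ is an isomorphism}\}.$$
The question whether $BM(n)\cong Q$ is usually attributed to Pełczyński and appears in West's problem list [W].

### Previous results

- $BM(n)$ is an absolute retract (Ageev, Bogatyi and Fabel [ABF]; Antonyan [A2]).
- $BM(2)\not\cong Q$ (Ageev and Bogatyi [AB]; Antonyan [A2]). Moreover, $BM(2)$ is not topologically homogeneous (Ageev and Repovš [AR]).
- For $n\ge2$, the complement of the Euclidean point in $BM(n)$ is a $Q$-manifold (Ageev, Bogatyi and Repovš [ABR]; Antonyan [A3]).

To my knowledge, the question had not been decided for any $n\ge3$. See [BT] for a 2026 account.

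West also asked whether $2^G/G\cong Q$ for a compact connected Lie group $G$ (see [W, A3]). Here $2^M$ is the space of non-empty closed subsets of $M$ with the Hausdorff metric. Toruńczyk and West [TW] showed that the answer is negative for the circle. Antonyan [A3] proved that $2^G/G$ is an absolute retract. His note [A4] states that $2^M/G\cong Q$ for non-transitive actions on Peano continua, and leaves the transitive case open.

### New results

**Theorem A.**

1. $BM(n)\cong Q$ for every $n\ge3$.
2. The Banach–Mazur compactum of $n$-dimensional complex normed spaces is homeomorphic to $Q$ for every $n\ge2$.
3. For $n\ge3$, the space of affine classes of convex bodies in $\mathbb R^n$ is homeomorphic to $Q$.
4. For $n\ge3$, the space of congruence classes of non-empty compact convex subsets of $\mathbb R^n$ is homeomorphic to $Q\times[0,1)$.

Thus the spaces $BM(n)$, $n\ge3$, are topologically homogeneous and mutually homeomorphic. In particular, the topological version of [BT, Problem 23] has a negative answer. For $n\ge3$, part 4 answers affirmatively Belegradek's questions [Be, §1] whether the space of congruence classes is homogeneous, and whether the class of the ball is a Z-set with contractible complement. The spaces in parts 3 and 4 were related to $BM(n)$ in [AJ]. We treat all four parts directly.

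Theorem A follows from a general result. For the trivial group, it is Keller's theorem [K].

**Theorem B.** Let a compact Lie group $G$ act continuously by affine maps on a metrizable compact convex subset $K$ of a Hausdorff locally convex space. Let $N$ be the normalizer in $G$ of a maximal torus. If the fixed set $K^N$ is infinite-dimensional, then $K/G\cong Q$.

**Theorem C.** Let a compact Lie group $G$ act effectively and transitively on a connected manifold $M$ of positive dimension. Then $2^M/G\cong Q$ if and only if the identity component $G^0$ is non-abelian.

In particular, for connected $G$ acting on itself by translations, $2^G/G\cong Q$ if and only if $G$ is non-abelian.

### The idea

The difficulty in Theorem A lies at the Euclidean norm. It is the only $O(n)$-invariant norm up to scale, so no $O(n)$-equivariant deformation can move it to a non-Euclidean norm.

We show that it suffices to move it equivariantly with respect to $N$ alone. The passage from $N$ to $G$ uses Oliver's transfer, in the way that transfer is used to prove the Conner conjecture [O, LMM]. For $n\ge3$, the group $N$ is not transitive on the sphere, so there are many $N$-invariant norms to move towards. For $n=2$ we have $N=O(2)$, which explains the exception.

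## 2. Quoted results

Throughout, $G$ is a compact Lie group, possibly disconnected, $T$ is a maximal torus, and $N=N_G(T)$. Subgroups are closed and maps are continuous. Metrics on $G$-spaces are invariant, and orbit spaces carry the quotient metric. We write $G_x$ for a stabilizer and $X^H$ for a fixed set. A $G$-AR (respectively $G$-ANR) is an absolute (neighbourhood) retract for metrizable $G$-spaces.

**(F1) Slices** [Br, Ch. II; P]. Let $x$ be a point of a metrizable $G$-space $X$. There are an invariant open neighbourhood $U$ of $x$ and an equivariant retraction $\rho:U\to Gx$. Stabilizers of points of $U$ are conjugate to subgroups of $G_x$. The slice $\Sigma=\rho^{-1}(x)$ can be chosen inside any neighbourhood of $x$, and $\Sigma/G_x\to U/G$ is a homeomorphism.

Paths in $X/G$ lift to $X$. The group $G$ has only countably many conjugacy classes of closed subgroups.

**(F2) Equivariant ANRs.** If $X$ is a $G$-A(N)R, then $X/G$ is an A(N)R [A1]. An invariant open subset of a $G$-ANR is an $H$-ANR for every $H\le G$, and its $H$-fixed set is an ANR.

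Every $G$-ANR has the $G$-homotopy type of a $G$-CW complex. A $G$-map between $G$-ANRs that is a weak homotopy equivalence on all fixed sets is a $G$-homotopy equivalence [JS, AE].

**(F3) Oliver's transfer** [O, LMM]. Let $Y$ be a $G$-CW complex, $H\le G$, and $R$ an abelian group. Let $\pi:Y/H\to Y/G$ be the projection. There is a homomorphism
$$\tau:H^j(Y/H;R)\to H^j(Y/G;R)$$
such that $\tau\pi^*$ is multiplication by the Euler characteristic $\chi(G/H)$.

**(F4) The normalizer.** The closed manifold $G/N=G^0/N_{G^0}(T)$ has the rational cohomology of a point [Bo]. Hence $\chi(G/N)=1$. By the Lefschetz theorem, every element of $G$ has a fixed point on $G/N$, and so lies in a conjugate of $N$.

**(F5) Z-sets** [T1, DW; see also BCK]. For a closed subset $A$ of a compact ANR $Y$, the following are equivalent. When they hold, $A$ is called a *Z-set*.

- (a) The identity of $Y$ is a uniform limit of maps $Y\to Y\setminus A$.
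- (b) For every open $U\subset Y$, the inclusion $U\setminus A\to U$ is a weak homotopy equivalence.
- (c) $H_*(U,U\setminus A;\mathbb Z)=0$ for every open $U\subset Y$, and $A$ is 1-LCC.

Here *1-LCC* means that every neighbourhood $O$ of a point of $A$ contains a neighbourhood $O'$ of that point such that loops in $O'\setminus A$ are null-homotopic in $O\setminus A$.

**(F6) The Hilbert cube.** A compact AR is homeomorphic to $Q$ if, for every $\varepsilon>0$, it has two self-maps $\varepsilon$-close to the identity with disjoint images (Toruńczyk [T2]).

Points of $Q$ are Z-sets, so their complements are contractible. The cone over $Q$ is homeomorphic to $Q$. Homeomorphisms between Z-sets of $Q$ extend to homeomorphisms of $Q$ [C].

## 3. Z-sets in orbit spaces

The following theorem is the main step.

**Theorem 3.1.** Let $X$ be a compact $G$-ANR and $A\subset X$ a closed invariant subset. Suppose that
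$$A\cap X^H\text{ is a Z-set in }X^H\text{ for every }H\le N.\tag{3.1}$$
Then $A/G$ is a Z-set in $X/G$.

*Proof.* By (F2), $X/G$ is an ANR. We verify (F5)(c). Let $\pi:X\to X/G$ be the orbit map.

*Step 1: homology.* Every non-empty open subset of $X/G$ has the form $U/G$, with $U$ open and invariant. By (3.1), the inclusion $U\setminus A\to U$ is a weak homotopy equivalence on $H$-fixed sets for every $H\le N$. By (F2), it is an $N$-homotopy equivalence.

Replace this inclusion, up to $G$-homotopy equivalence, by a cellular $G$-map $f:Y'\to Y$ of $G$-CW complexes. Let $Z$ be its unreduced mapping cone. Then $Z/N$ is the mapping cone of the homotopy equivalence $f/N$, so it is contractible.

By (F3) and (F4), the map
$$H^j(Z/G;R)\to H^j(Z/N;R)$$
is injective for all $j$ and $R$. Taking $R=\mathbb Q/\mathbb Z$ shows that the connected space $Z/G$ is integrally acyclic. Since $Z/G$ is the mapping cone of $f/G$, we obtain
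$$H_*\big(U/G,(U\setminus A)/G;\mathbb Z\big)=0.$$

*Step 2: loops.* Let $x\in A$, put $H=G_x$, and let $O$ be an open neighbourhood of $\pi(x)$. Choose an open ball about $x$ that contracts in $\pi^{-1}(O)$. Let $B$ be the component of $x$ in that ball. Then $B$ is open, path-connected and $H$-invariant. Choose a slice $\Sigma\subset B$ at $x$, and put $O'=\pi(\Sigma)$.

Let $\omega$ be a loop in $O'\setminus\pi(A)\cong(\Sigma\setminus A)/H$. Lift it to a path $\sigma$ in $\Sigma\setminus A$. This path runs from some point $s$ to $hs$, where $h\in H$.

By (F4), the closed subgroup $L$ generated by $h$ is conjugate to a subgroup of $N$. Hence $A\cap X^L$ is a Z-set in $X^L$, and in particular is nowhere dense there. Since $x\in B\cap X^L$, there is a point $y\in B\setminus A$ with $hy=y$.

Condition (3.1) for the trivial subgroup says that $A$ is a Z-set in $X$. Thus $B\setminus A$ is path-connected. Choose a path $\alpha$ in it from $y$ to $s$. Then
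$$\beta=\alpha\cdot\sigma\cdot(h\alpha)^{-1}$$
is a loop in $B\setminus A$. It is null-homotopic in $\pi^{-1}(O)$, and hence in $\pi^{-1}(O)\setminus A$ by (F5)(b).

The projection of $\beta$ is $(\pi\alpha)\cdot\omega\cdot(\pi\alpha)^{-1}$. Therefore $\omega$ is null-homotopic in $O\setminus\pi(A)$. ∎

**Corollary 3.2.** Let $X$ be a compact $G$-AR, and let $A$ be a closed invariant subset satisfying (3.1). Suppose that for every compact invariant $C\subset X\setminus A$ there are pairs of $G$-maps $f_0,f_1:C\to X$ with disjoint images, arbitrarily close to the inclusion. Then $X/G\cong Q$.

*Proof.* The space $X/G$ is a compact AR. Theorem 3.1 gives a map $u:X/G\to(X\setminus A)/G$ as close to the identity as we wish. Its image is $C/G$ for a compact invariant $C\subset X\setminus A$.

The images of $f_0$ and $f_1$ are invariant, so they remain disjoint in $X/G$. Apply (F6) to $(f_0/G)\circ u$ and $(f_1/G)\circ u$. ∎

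## 4. Proof of Theorem B

**Linearization.** Choose continuous affine functions $a_j:K\to[-1,1]$, $j\ge1$, that separate points. The map
$$x\longmapsto\big(g\mapsto(2^{-j}a_j(g^{-1}x))_{j\ge1}\big)$$
is an affine equivariant embedding of $K$ in $L^2(G;\ell_2)$. We may therefore assume that $K$ lies in a Hilbert space on which $G$ acts orthogonally, and that $\operatorname{diam}K\le1$.

The set $K$ is a $G$-AR. Indeed, a $G$-map into $K$ from a closed invariant subset of a metrizable $G$-space has a continuous extension $f$ by Dugundji's theorem. Then $z\mapsto\int_G g^{-1}f(gz)\,dg$ is an equivariant extension.

**Finite-dimensional approximation.** Call a vector *$G$-finite* if its orbit spans a finite-dimensional space. We claim that $G$-finite vectors are dense in $K^H$ for every $H\le G$.

Let $x\in K^H$, and let $\psi\ge0$ be a representative function on $G$ with integral one. Then $\int_G\psi(g)gx\,dg$ is a $G$-finite point of $K$. By the Peter–Weyl theorem, $\psi$ can be chosen uniformly close to any continuous probability density, so such points approximate $x$. Averaging them over $H$ preserves $G$-finiteness and does not increase their distance to $x$. This proves the claim.

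Fix $0<\varepsilon<1$, and choose a finite $\varepsilon$-net of $G$-finite points in $K$. The convex hull $P$ of their orbits is compact and invariant. It spans a finite-dimensional invariant subspace $E_0$. The nearest-point map $r:K\to P$ is continuous, equivariant and $\varepsilon$-close to the identity.

**The exceptional set.** Put
$$A=\{x\in K:\dim K^{G_x}<\infty\}.$$
This set is invariant. It is closed, because the stabilizers of points near $x$ are conjugate to subgroups of $G_x$.

If $K^H$ is finite-dimensional, its linear span is spanned by $G$-finite vectors, by the claim. Hence $G\cdot K^H$ spans a finite-dimensional space. There are only countably many conjugacy classes of subgroups, so $A$ lies in a linear subspace $F$ of at most countable algebraic dimension.

The compact convex set $K^N$ is infinite-dimensional. Every finite-dimensional subspace therefore meets it in a closed nowhere dense subset. By Baire's theorem there is a point
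$$y\in K^N\setminus(F+E_0).$$
The map
$$x\longmapsto(1-\varepsilon)r(x)+\varepsilon y$$
is $N$-equivariant and $2\varepsilon$-close to the identity, and its image misses $F$. It thus sends $K^H$ into $K^H\setminus A$ for every $H\le N$. Since $\varepsilon$ was arbitrary, (3.1) holds.

**Disjoint maps.** We glue over slices by convex combinations, as in [ABR]. Let $C\subset K\setminus A$ be compact and invariant. Cover $C$ by invariant open sets $U_1,\dots,U_m$ with equivariant retractions $\rho_i:U_i\to Gx_i$, where $x_i\in C$. Choose an invariant partition of unity $(\lambda_i)$ on $C$ subordinate to this cover.

Each $K^{G_{x_i}}$ is infinite-dimensional. We can therefore choose, successively, $G$-finite vectors
$$y_i\in K^{G_{x_i}}\setminus E_{i-1},\qquad\text{where }E_i=E_{i-1}+\operatorname{span}(Gy_i).$$
For $x\in U_i$ with $\rho_i(x)=gx_i$, put $q_i(x)=gy_i$. This is a well-defined $G$-map, and so is
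$$q=\sum_i\lambda_iq_i:C\to K.$$

Given $x\in C$, let $i$ be the largest index with $\lambda_i(x)>0$. The space $E_{i-1}$ is invariant, so $q_i(x)\notin E_{i-1}$. All earlier summands lie in $E_{i-1}$. Hence $q(x)\notin E_0$.

It follows that
$$f_0=r|_C,\qquad f_1=(1-\varepsilon)r|_C+\varepsilon q$$
have disjoint images: the first lies in $E_0$, and the second misses $E_0$. Both maps are $2\varepsilon$-close to the inclusion. Corollary 3.2 gives $K/G\cong Q$. ∎

## 5. Proof of Theorem A

To apply Theorem B we need a *convex* set of representatives. We use the minimal mean width position of Giannopoulos and Milman [GM], whose defining equations are linear in the support function. We prove the properties that we need.

Let $V=\mathbb F^n$, where $\mathbb F=\mathbb R$ or $\mathbb C$, and let $G=O(n)$ or $U(n)$ respectively. Regard $V$ as a real Euclidean space, and let $\gamma$ be a standard Gaussian vector in it. Let $\mathfrak p$ be the space of self-adjoint $\mathbb F$-linear operators of trace zero.

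Identify a non-empty compact convex set $D\subset V$ with its support function $p(x)=\max_{a\in D}\langle a,x\rangle$. The Hausdorff metric becomes the uniform metric on the unit sphere. Define
$$
\begin{aligned}
K_1&=\{p:\ \mathbb E\,p(\gamma)=1,\ \ \mathbb E[p(\gamma)\gamma]=0\},\\
K_2&=\{p\in K_1:\ \mathbb E[p(\gamma)\langle S\gamma,\gamma\rangle]=0\text{ for all }S\in\mathfrak p\},\\
K_3&=\{p\in K_2:\ p(\zeta x)=p(x)\text{ for all }x\in V,\ \zeta\in\mathbb F,\ |\zeta|=1\}.
\end{aligned}
$$
These sets are closed, convex and $G$-invariant.

Gaussian integration by parts gives $\mathbb E[p(\gamma)\gamma]=\mathbb E\nabla p(\gamma)\in D$. This point is the Steiner point of $D$. Thus $0\in D$ when $p\in K_1$, and then every $a\in D$ satisfies
$$1=\mathbb E\,p(\gamma)\ge\mathbb E\max(0,\langle a,\gamma\rangle)=|a|/\sqrt{2\pi}.$$
By Blaschke's selection theorem, the three sets are compact.

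Call $p$ and $p'$ *equivalent* if $p'=p\circ A+\ell$, with $A\in GL(n,\mathbb F)$ and $\ell$ real-linear. For $\mathbb F=\mathbb R$, this is affine equivalence of convex sets. For two norms, evenness forces $\ell=0$, so it is linear isometry.

**Lemma 5.1.** Every element of $K_3$ is a norm, and every equivalence class of norms meets $K_3$ in exactly one $G$-orbit. For $\mathbb F=\mathbb R$, the same statements hold for $K_2$ and convex bodies.

*Proof.* For a support function $p$ and $S\in\mathfrak p$, put
$$\varphi(t)=\mathbb E\,p(e^{tS}\gamma).$$
Adding a linear function to $p$ does not change $\varphi$. Since $e^{tS}$ preserves volume,
$$\varphi(t)=(2\pi)^{-d/2}\int_Vp(x)\exp\big(-|e^{-tS}x|^2/2\big)\,dx,\qquad d=\dim_{\mathbb R}V.$$
Thus $\varphi$ is real-analytic, and
$$\varphi'(0)=\mathbb E[p(\gamma)\langle S\gamma,\gamma\rangle].\tag{5.1}$$

The function $\varphi$ is also convex. To see this, take a real orthonormal eigenbasis $(e_j)$ of $S$, with eigenvalues $s_j$. The function
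$$\Phi(a_1,\dots,a_d)=\mathbb E\,p\Big(\sum_ja_j\gamma_je_j\Big)$$
is jointly convex, and is even in each variable. It is therefore non-decreasing in each variable on the positive orthant. Hence $\varphi(t)=\Phi(e^{ts_1},\dots,e^{ts_d})$ is convex.

*Non-degeneracy.* Let $p\in K_3$, or let $p\in K_2$ with $\mathbb F=\mathbb R$. Suppose that $D$ has empty interior. Since $0\in D$, it then spans a proper non-zero $\mathbb F$-subspace $Z$. Choose $S\in\mathfrak p$ equal to the identity on $Z$ and to a negative scalar on $Z^\perp$. Then $\varphi(t)=e^t$. This contradicts (5.1) and the definition of $K_2$.

*Existence.* Let $p$ be the support function of a convex body. After a translation, which is unnecessary for a norm, we have $p(x)\ge c|x|$ with $c>0$. Consequently, for some $c'>0$,
$$\mathbb E\,p(A\gamma)\ge c'\|A\|\quad\text{for all }A.\tag{5.2}$$
So $\mathbb E\,p(A\gamma)$ attains a minimum on $\{A:|\det A|=1\}$. By (5.1), at a minimizer the function $p\circ A$ satisfies the equations involving $\mathfrak p$. Scaling and adding a linear function preserve these equations and bring it into $K_2$. If $p$ is a norm, scaling alone brings it into $K_3$.

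*Uniqueness.* Suppose that $p$ and $p\circ A+\ell$ both belong to the set in question. Write $A=\lambda e^Su$, with $\lambda>0$, $S\in\mathfrak p$ and $u\in G$. By $G$-invariance we may assume $u=1$.

Applying (5.1) to both functions gives $\varphi'(0)=\varphi'(1)=0$. By convexity, $\varphi$ is constant on $[0,1]$. By analyticity, it is constant on $\mathbb R$. A non-zero $S\in\mathfrak p$ has a positive eigenvalue, so (5.2) forces $S=0$. The equations defining $K_1$ now give $\lambda=1$ and $\ell=0$. ∎

Hausdorff convergence to a convex body implies convergence in the Banach–Mazur distance. Lemma 5.1 therefore gives a continuous bijection from $K_3/G$ onto the real or complex Banach–Mazur compactum. By compactness it is a homeomorphism. In the same way, $K_2/O(n)$ is the space of affine classes of convex bodies in $\mathbb R^n$, with the affine Banach–Mazur metric.

**Lemma 5.2.** Suppose that $\mathbb F=\mathbb R$ and $n\ge3$, or that $\mathbb F=\mathbb C$ and $n\ge2$. Then $K_3^N$ is infinite-dimensional.

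*Proof.* In the real case, $\dim N=\lfloor n/2\rfloor<n-1$. In the complex case, $\dim N=n<2n-1$. So $N$ has infinitely many orbits on the unit sphere.

Smooth invariant functions separate orbits, and hence form an infinite-dimensional space. Those orthogonal to all polynomials of degree at most two form a subspace $\mathcal F$ of finite codimension.

For $f\in\mathcal F$, put
$$p_t(x)=\frac{|x|}{\mathbb E|\gamma|}\Big(1+t\,f(x/|x|)\Big),\qquad p_t(0)=0.$$
At a point of the unit sphere, the Hessian of $|x|$ is the identity on the tangent space. The radial direction lies in the kernel of the Hessian of every smooth 1-homogeneous function. Thus, for small $|t|$, the function $p_t$ is convex and is positive away from zero.

It is $N$-invariant, and $N$ contains the scalars of modulus one. Integration in polar coordinates now shows that $p_t\in K_3^N$. Hence the affine hull of $K_3^N$ contains a translate of $\mathcal F$. ∎

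Since $K_3\subset K_2\subset K_1$, Theorem B gives
$$K_1/G\cong K_2/G\cong K_3/G\cong Q$$
in these dimensions. This proves parts 1–3.

For part 4, translate each compact convex set so that its Steiner point is zero. This operation is continuous and compatible with isometries. It identifies the space of congruence classes with
$$\{tp:t\ge0,\ p\in K_1\}/O(n),$$
which is the open cone over $K_1/O(n)\cong Q$.

The closed cone over $Q$ is a Hilbert cube, and its base is a Z-set homeomorphic to $Q$. By (F6), this pair is homeomorphic to $(Q\times[0,1],Q\times\{1\})$. The open cone is therefore homeomorphic to $Q\times[0,1)$. ∎

## 6. Proof of Theorem C

Give the homogeneous space $M$ an invariant Riemannian metric. Put $X=2^M$ and $X_0=X\setminus\{M\}$.

We use two known facts. The hyperspace of a Peano continuum with a $G$-action is a $G$-AR [A3]. The hyperspace of a non-degenerate Peano continuum is a Hilbert cube [CS]. The second fact gives
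$$X^H\cong2^{M/H}\cong Q\quad\text{whenever }H\text{ is not transitive on }M.\tag{6.1}$$
Since $M$ is connected, all orbits of a non-transitive subgroup have positive codimension.

### 6.1. Non-abelian identity component

We apply Corollary 3.2 with $A=\{M\}$.

Suppose that $T$ were transitive. Being abelian and effective, it would act freely. Every element of $G^0$ is conjugate into $T$, so $G^0$ would act freely too. This forces $G^0=T$, contrary to assumption.

Thus $T$ is not transitive. Neither is $N$, since $N/T$ is finite. Now (6.1) and (F6) give (3.1).

Let $C\subset X_0$ be compact and invariant. Take any $\delta>0$ so small that $d_H(B,M)\ge3\delta$ for all $B\in C$. Let $f_0(B)$ be the closed $\delta$-neighbourhood of $B$. Then $f_0$ is a $G$-map, and every set $f_0(B)$ is the closure of its interior.

Cover $C$ by finitely many invariant open sets $U_i$ with equivariant retractions $\rho_i:U_i\to G\cdot B_i$, where $B_i\in C$. We choose these sets so small that $d_H(\rho_i(B),B)<\delta$ on $U_i$. Choose invariant functions $\lambda_i:C\to[0,1]$, supported in $U_i$, with $\max_i\lambda_i=1$.

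Let $H_i$ be the stabilizer of $B_i$. It is not transitive, because $B_i\ne M$. Choose a path $c_i:[0,1]\to M$ that starts in $B_i$, stays within distance $3\delta$ of $B_i$, and ends at distance exactly $3\delta$.

For $B\in C\cap U_i$ with $\rho_i(B)=gB_i$, put
$$O_i(B)=gH_i\,c_i(\lambda_i(B)).$$
This set does not depend on the choice of $g$, and it depends continuously and equivariantly on $B$. Define
$$f_1(B)=f_0(B)\cup\bigcup_{i:\,B\in U_i}O_i(B).$$
If $\lambda_i(B)=0$, then $O_i(B)\subset gB_i\subset f_0(B)$. Hence $f_1$ is continuous. It is equivariant and $4\delta$-close to the inclusion.

For an index with $\lambda_i(B)=1$, the set $O_i(B)$ lies at distance more than $2\delta$ from $B$. So $f_1(B)\setminus f_0(B)$ is a non-empty relatively open subset of $f_1(B)$. It is contained in finitely many compact submanifolds of positive codimension. Therefore $f_1(B)$ is not the closure of its interior.

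The maps $f_0$ and $f_1$ thus have disjoint images, and $X/G\cong Q$.

### 6.2. Abelian identity component

Now let $G^0=T$. This group acts freely and transitively on $M$. Hence $M=T$ and $G=T\rtimes W$, where $W\le GL(k,\mathbb Z)$ is finite and $k=\dim M\ge1$. We shall prove that
$$H_{5k-1}(X_0/G;\mathbb Q)\ne0.\tag{6.2}$$
The complement of a point in $Q$ is contractible, so this implies $X/G\not\cong Q$.

For an orthogonal representation $V$ of a compact Lie group $L$, with unit sphere $S(V)$, put
$$h_j(V,L)=\widetilde H_{j-1}(S(V)/L;\mathbb Q).$$
This is the rational Borel–Moore homology of $V/L$. If $L'$ is a normal subgroup of finite index, then $h_j(V,L)$ is naturally the space of $L/L'$-invariants in $h_j(V,L')$.

Let $L\le T$, and let $\chi$ be a character of $L$ that is non-trivial on $L^0$. We also write $\chi$ for the associated complex line. The complement of $V/L$ in $(V\oplus\chi)/L$ is $(V/\ker\chi)\times(0,\infty)$. We obtain an exact sequence, natural for inclusions of $V$:
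$$h_j(V,\ker\chi)\to h_j(V,L)\to h_j(V\oplus\chi,L)\xrightarrow{\ \mathrm{res}\ }h_{j-1}(V,\ker\chi).\tag{6.3}$$

The next lemma is in the spirit of the computations of Hughes and Swartz [HS].

**Lemma 6.1.** Let $L\le T$ have dimension $l$, and let $V$ be a unitary representation of $L$ with finite kernel.

1. $h_j(V,L)=0$ unless $j\equiv l\pmod2$.
2. If $\chi$ is non-trivial on $L^0$, then $h_j(V,L)\to h_j(V\oplus\chi,L)$ is injective.

*Proof.* We prove part 1 by induction on $\dim_{\mathbb C}V$, for all $L$ at once. We may assume that $L$ is connected. A trivial summand shifts degrees by two, so we may also assume that there is none.

If $\dim_{\mathbb C}V=l$, then $V/L\cong[0,\infty)^l$. Its Borel–Moore homology vanishes for $l>0$ and lies in degree zero for $l=0$.

Otherwise $V=V_0\oplus\chi$, where $V_0$ has finite kernel and $\chi$ is non-trivial. Since $\dim\ker\chi=l-1$, the claim follows from (6.3) for $V_0$ and the inductive hypothesis.

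For part 2, note that by part 1 one of the first two groups in (6.3) is zero. ∎

**Lemma 6.2.** There are an orthogonal $G$-representation $V$ with $V^T=0$ and a class $z\in h_{5k}(V,G)$ with the following property. For every orthogonal $G$-representation $V'$ with $(V')^T=0$, the image of $z$ in $h_{5k}(V\oplus V',G)$ is non-zero.

*Proof.* Put $W_0=W\cap\{\pm1\}$. Choose linearly independent characters $\chi_1,\dots,\chi_k\in\mathbb Z^k$ such that
$$w\chi_i\notin\mathbb Q\chi_1\quad\text{for all }i\text{ and all }w\in W\setminus W_0.\tag{6.4}$$
No element of $W\setminus W_0$ is scalar, so each successive choice only has to avoid finitely many proper subspaces of $\mathbb Q^k$.

Let $V_1=\bigoplus_i\chi_i^{\oplus3}$. If $-1\in W_0$, let it act on $V_1$ by complex conjugation. Induce this real representation from $T\rtimes W_0$ to $G$, obtaining
$$V=\bigoplus_{w\in W/W_0}wV_1.$$

The space $V_1/T$ is a product of $k$ open cones over $\mathbb CP^2$. Hence $h_{5k}(V_1,T)$ is one-dimensional. Let $c$ be a generator. Complex conjugation preserves the orientation of $\mathbb CP^2$, so $c$ is $W_0$-invariant. Define
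$$z=\sum_{w\in W/W_0}w_*c\ \in\ h_{5k}(V,T)^W=h_{5k}(V,G).$$

Split off one copy of $\chi_1$ from $V_1$, writing $V_1=V_1^-\oplus\chi_1$ and $V=V^-\oplus\chi_1$. For $w\notin W_0$ we have $wV_1\subset V^-$, so $\mathrm{res}(w_*c)=0$.

On the other hand, $V_1^-/T$ has dimension $5k-2$. By (6.3), the class $\mathrm{res}(c)$ is non-zero in $h_{5k-1}(V_1^-,\ker\chi_1)$. By (6.4), the remaining characters of $V^-$ are non-trivial on $(\ker\chi_1)^0$. By Lemma 6.1, this class therefore stays non-zero in $h_{5k-1}(V^-,\ker\chi_1)$. Thus $\mathrm{res}(z)\ne0$, and $z\ne0$.

Finally, $V'$ restricts to $T$ as a sum of non-trivial characters. Lemma 6.1 shows that the image of $z$ in $h_{5k}(V\oplus V',T)$ is non-zero. This image is $W$-invariant, which proves the lemma. ∎

We now prove (6.2). The sphere $S(V)$ is a finite $G$-CW complex [I]. None of its stabilizers $H$ contains $T$, so each has dimension less than $k$ and is non-transitive on $M$. By (6.1), the spaces $X_0^H$ are contractible. Extending cell by cell gives a $G$-map $a:S(V)\to X_0$.

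View $z$ as a class in $H_{5k-1}(S(V)/G;\mathbb Q)$, and suppose that its image in $X_0/G$ is zero. Then its image is already zero in $C/G$, for some compact invariant $C\subset X_0$ containing $a(S(V))$.

For $B\in C$, the function $\operatorname{dist}(\cdot,B)\in L^2(M)$ is non-constant. By the Peter–Weyl theorem and compactness, there is a finite-dimensional invariant space $V'$ of mean-zero functions onto which all these functions have non-zero orthogonal projection. Normalizing the projection gives a $G$-map $b:C\to S(V')$. Since $T$ is transitive, $(V')^T=0$.

The equivariant homotopy
$$v\longmapsto\big(\cos\theta\cdot v,\ \sin\theta\cdot b(a(v))\big),\qquad0\le\theta\le\pi/2,$$
joins the inclusion $S(V)\to S(V\oplus V')$ to a map that factors through $C$. So $z$ maps to zero in $S(V\oplus V')/G$, contradicting Lemma 6.2. This proves (6.2) and Theorem C. ∎
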